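\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[top=2.2cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G_{\mathrm m}}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\hmu}{\hat\mu}
\newcommand{\mm}{\mathrm m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\title[Polynomial bounds for unlikely intersections]{Polynomial bounds for unlikely intersections\\ of curves in tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

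\begin{document}

\begin{abstract}
We prove that an irreducible complex curve of degree $d$ in $\GG^n$, not contained in a proper algebraic subgroup, has at most $(2d)^{\kappa}$ points on the union of the algebraic subgroups of dimension $n-2$, where $\kappa$ depends only on $n$. Neither the height of the curve nor its field of definition enters the bound. The result extends to approximate relations modulo a group of finite rank. The proof sorts the coordinates by the size of their heights and compares the different sizes by means of auxiliary polynomials.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of ``unlikely intersections'' on a curve $X$ in the torus $\GG^n$, $n\ge2$. Write $X_{(n-2)}$ for the set of points of $X$ whose coordinates satisfy two independent multiplicative relations. Our starting point is the following result:

\begin{thm}[\cite{BMZ99,Mau08,BMZ08}]\label{finite}
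If $X\subset\GG^n$ is an irreducible complex curve, not contained in a proper algebraic subgroup, then $X_{(n-2)}$ is finite.
\end{thm}

Bombieri, Masser and Zannier first treated the curves over $\Qbar$ which are \emph{transverse}, that is, not contained in any translate of a proper algebraic subgroup. Capuano, Masser, Pila and Zannier \cite{CMPZ} reproved that case by counting rational points on Grassmannians. Their counting step is uniform in families, but the final estimate still depends on the height of $X$ and on its field of definition. We shall prove a bound which is free of both and is polynomial in the degree.

\begin{thm}\label{main}
For every $n\ge2$ there is $\kappa=\kappa(n)$ such that every curve $X$ as in Theorem \ref{finite}, of degree $d$, satisfies
\[ |X_{(n-2)}|\le(2d)^{\kappa}. \]
\end{thm}

In particular, each of these points has degree at most $(2d)^\kappa$ over any field of definition of $X$. We deduce Theorem \ref{main} from a statement which allows approximate relations with real exponents. For $P\in\GG^n(\Qbar)$ and $u\in\RR^n$, put $|u|=\sum|u_i|$ and $P^u=\prod x_i(P)^{u_i}\in\Qbar^\times\otimes\RR$. The Weil height $h$ extends to a seminorm on this space. For a subgroup $\Gamma\subset\Qbar^\times$, let $h_\Gamma$ denote the distance from $\Gamma_\RR=\Gamma\otimes\RR$.

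\begin{thm}\label{general}
For every $n\ge 2$ there is $\kappa=\kappa(n)$ with the following property. Let $X\subset\GG^n$ be an irreducible transverse curve of degree $d$ over $\Qbar$, and let $\Gamma\subset\Qbar^\times$ have finite rank $r$. Then at most $(2d)^{\kappa(r+1)}$ points $P\in X(\Qbar)$ admit a two-dimensional subspace $\Lambda_P\subset\RR^n$ with
\[ h_\Gamma(P^u)\le(2d)^{-\kappa}|u|\qquad\text{for all }u\in\Lambda_P. \]
\end{thm}

For $n=2$, Theorem \ref{main} counts torsion points, and Beukers and Smyth \cite{BS} obtained the bound $11d^2$. Bounds of the shape of Theorem \ref{general} for the Mordell--Lang problem, which covers $n=2$, are due to R\'emond \cite{Rem}. For larger $n$, finiteness with approximate relations was studied by Habegger \cite{Hab09} and Maurin \cite{Mau11}, and Cohen and Zannier \cite{CZ} found uniform bounds for special curves.

Very recently, proofs of the Zilber--Pink conjecture for mixed Shimura varieties were announced by Alp\"oge with a collaborator (in an effective form) and by OpenAI; see the account in \cite{DO}. That conjecture, applied to fibre powers of the family of all curves of degree $d$ (compare \cite{Sto}), yields some bound in terms of $n$ and $d$. However, the dimension of these fibre powers grows with $d$, and the deduction does not give a polynomial bound. To our knowledge, no bound polynomial in $d$ and independent of the coefficients was known for any $n\ge3$. The announced results are not used here.

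Our proof borrows several ideas. The division into points of comparable heights and points of very different heights is the one familiar from the work of Mumford and Vojta. Approximating the relations by a homomorphism, and then applying a Bogomolov-type bound after an isogeny, comes from Viada \cite{Via} and Habegger \cite{Hab09}. Auxiliary polynomials are built from small points as in Amoroso and David \cite{AD}. The two main additional ingredients are Theorem \ref{thinthm}, which replaces the usual appeal to the Ax--Schanuel theorem, and Proposition \ref{mumford}, which replaces the moduli of $X$ by a bounded number of copies of $X$ itself.

\begin{rmk}
The exponent in Theorem \ref{main} cannot be smaller than $2$. Indeed, the points $(x,y,x-2,\dots,x-n+1)$ with $x^d+y^d=1$ form a transverse curve of degree $d$, and $x,y$ are both roots of unity at $2d^2$ of them. The statement one would most like is $|X_{(n-2)}|\le c(n)d^2$. We have not been able to prove or disprove it. Our argument proceeds by contradiction and does not provide a numerical value of $\kappa$.
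\end{rmk}

\section{Preliminaries}

The letter $c$ denotes positive constants depending only on $n$, not always the same. Curves are irreducible and, unless otherwise stated, defined over $\Qbar$. Images of curves are replaced by their Zariski closures, and degrees are taken in projective space. A \emph{plane} is a two-dimensional real vector subspace. We put $h(P)=\max_i h(x_i(P))$, so that $h(P^u)\le|u|h(P)$. If $\Gamma$ has finite rank, $h$ is a norm on $\Gamma_\RR$.

The height $h(f)$ of a nonzero Laurent polynomial is the projective height of its coefficients. Using the Mahler measure at the infinite places instead gives a height $\mm(f)\ge0$ with $\mm(fg)=\mm(f)+\mm(g)$. If $f$ has $N$ terms, then $\mm(f)\le h(f)+\log N$. If $f$ is a polynomial, $h(f)-\mm(f)$ is at most the sum of its partial degrees.

For a curve $Y$, let $\mu(Y)$ be the infimum of the numbers which bound the heights of infinitely many points of $Y$, and put $\hmu(Y)=1+\mu(Y)$. For nonconstant functions $f_1,\dots,f_k$ on a curve, define $\mu(f_1,\dots,f_k)$ in the same way from $\sum h(f_i(P))$. Let $\langle f_i,f_j\rangle\ge0$ be the arithmetic intersection number of the pull-backs of $\mathcal O(1)$ with its canonical metric. It is symmetric, and $\langle f^a,g\rangle=a\langle f,g\rangle$ for integers $a\ge1$. Zhang's inequalities \cite{Zha} read
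\begin{equation}\label{zhang}
\frac{\sum_{i<j}\langle f_i,f_j\rangle}{\sum_i\deg f_i}\le\mu(f_1,\dots,f_k)\le\frac{2\sum_{i<j}\langle f_i,f_j\rangle}{\sum_i\deg f_i}.
\end{equation}
On a transverse curve $C\subset\GG^2$ with irreducible equation $G$, one has $\langle x_1,x_2\rangle=\mm(G)$ (see \cite{Mai}). Hence, if $g$ is the sum of the partial degrees of $G$,
\begin{equation}\label{plane}
\mm(G)/(2g)\le\mu(C)\le2\,\mm(G)/g.
\end{equation}
By \cite[Corollary 2]{Hab16}, if these partial degrees are $g_1,g_2$, every point $(\xi_1,\xi_2)\in C$ satisfies
\begin{equation}\label{quasi}
h(\xi_2)\le2(g_1/g_2)h(\xi_1)+c\,g\,(g+h(G)).
\end{equation}
The theorem of Amoroso and David \cite{AD} bounds $\mu(Y)$ from below by $(\deg Y)^{-1/(n-1)}$, up to a constant and a power of $\log(3\deg Y)$, for transverse curves $Y\subset\GG^n$. We only need the consequence
\begin{equation}\label{ad}
\mu(Y)\ge c^{-1}(\deg Y)^{-2/(2n-3)}.
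\end{equation}
We use the absolute Siegel lemma in the following form.

\begin{lem}[{\cite[Lemme 4.7]{DP}}]\label{siegel}
Let $V\subset\Qbar^N$, $N\ge2$, be a subspace of codimension $\rho$ defined by linear forms of projective height at most $\eta$. Then $V$ has a basis whose projective heights have sum at most $\rho\eta+N\log N$. In particular, if $\rho\le N/2$, it contains a nonzero vector of height at most $\eta+2\log N$.
\end{lem}

The next lemma collects some standard estimates.

\begin{lem}\label{basic}
Let $Y\subset\GG^n$, $n\ge2$, be transverse of degree at most $d$, and let $G_l$ be the irreducible equation of its projection to $(x_1,x_l)$, $2\le l\le n$. With $K=(2d)^c$, we have:
\begin{itemize}
\item[(a)] $\hmu(Y)/K\le1+\max_l h(G_l)\le K\hmu(Y)$;
\item[(b)] $h(Q)\le K(\hmu(Y)+\hmu(QY))$ for every $Q\in\GG^n(\Qbar)$;
\item[(c)] if more than $K$ points of $Y$ have height at most $\eta$, then $\hmu(Y)\le K(1+\eta)$;
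\item[(d)] $\deg(x^a|_Y)\ge|a|/K$ for $a\in\ZZ^n$, and $h(Q)\le K\bigl(h(Q^u)/|u|+\hmu(Y)\bigr)$ for $Q\in Y$ and $0\ne u\in\RR^n$.
\end{itemize}
\end{lem}

\begin{proof}
The upper bound in (a) follows from \eqref{plane}. For the lower bound, use the points where $x_1$ is a root of unity.

By transversality the support of $G_l$ is not on a line. If $a,a'$ lie in it, translation by $Q$ multiplies the quotient of the corresponding coefficients by $Q^{a'-a}$. So (a) implies (b).

By B\'ezout's theorem, $G_l$ is up to a scalar the only polynomial of degree at most $\deg G_l$ vanishing at $d^2+1$ given points of the projection. Cramer's rule and (a) give (c).

The linear forms $a\mapsto\ord_\wp x^a$, for the places $\wp$ of $Y$, have integer coefficients bounded by $d$ and no common kernel. This gives the first part of (d). For the second, let $|u|=1$, $q\ge2n$, and choose $a\in\ZZ^n$ with $|a-qu|\le n$. Applying \eqref{plane} and \eqref{quasi} to the images of $Y$ under $(x^a,x_l)$, we get
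\[ h(Q)\le(2d)^c q^{-1}h(Q^a)+(qd)^c\hmu(Y). \]
(If $x^a$ and $x_l$ are dependent monomials, the bound for $h(x_l(Q))$ is immediate.) Now $h(Q^a)\le qh(Q^u)+nh(Q)$, and it suffices to take for $q$ a large fixed power of $2d$.
\end{proof}

To avoid a long hierarchy of exponents, we use an asymptotic language. Fix a non-principal ultrafilter on the positive integers and a sequence of integers $d\ge1$. In Sections 3 and 4, except in Propositions \ref{mumford} and \ref{vojta} and in the deduction of Theorem \ref{main}, all objects are sequences, $n$ is fixed, and assertions are meant for a set of indices in the ultrafilter. We write
\[ A\preceq B\ \text{ if }A\le(2d)^{\ell}B\text{ for some fixed }\ell,\qquad A\prec B\ \text{ if }A\le(2d)^{-\ell}B\text{ for each fixed }\ell. \]
For positive $A,B$, exactly one of $A\preceq B$ and $B\prec A$ holds. We call $A$ \emph{moderate} if $A\preceq1$ and \emph{negligible} if $A\prec1$. Vectors and linear forms are moderate if their norms are, and monomials if their exponents are. A relation asserted for all elements of a set is meant uniformly; equivalently, it holds whichever element is chosen at each index.

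\section{On ``thin'' curves}

Consider the line $(t,1-t,t-a)$, where $H=h(a)$ is very large. It has infinitely many points of height about $H$ on which the first two coordinates have bounded height. The reason is that its projection to these coordinates has bounded height. In this section we show that such behaviour always comes from a projection, even when the monomials have real exponents and the degree grows.

\begin{defn}
Let $Y\subset\GG^n$ be transverse of moderate degree, $H\ge1$, and $\Lambda\subset\RR^n$ a plane. We say that $Y$ is \emph{$H$-thin along $\Lambda$} if there is an infinite set $\Sigma\subset Y(\Qbar)$ with
\[ h(Q)\preceq H,\qquad h(Q^u)\prec|u|H\qquad(Q\in\Sigma,\ u\in\Lambda). \]
\end{defn}

A \emph{$q$-approximation} to $\Lambda$ is a homomorphism $s=(x^{a_1},x^{a_2})$ with $|a_i-qu_i|\le n$, where $u_1,u_2$ is an orthonormal basis of $\Lambda$. Thinness can be tested on one plane curve:

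\begin{lem}\label{test}
Let $Y$ be transverse of moderate degree with $\hmu(Y)\preceq H$. Let $s$ be a $q$-approximation to $\Lambda$, for an integer $q\succ1$. If $\mu(s(Y))\prec qH$, then $Y$ is $H$-thin along $\Lambda$.
\end{lem}

\begin{proof}
Choose a positive integer $N\prec q$ with $\mu(s(Y))\le NH$. The left inequality in \eqref{zhang} gives
\[ \langle x^{a_1},x^{a_2}\rangle\preceq qNH,\qquad\langle x^{a_i},x_l^N\rangle=\frac Nq\langle x^{a_i},x_l^q\rangle\preceq qNH,\qquad\langle x_l^N,x_{l'}^N\rangle\preceq N^2H. \]
Also $\deg x^{a_1}\succeq q$ by Lemma \ref{basic}(d). The right inequality in \eqref{zhang}, applied to $x^{a_1},x^{a_2},x_1^N,\dots,x_n^N$, gives infinitely many $Q$ with $h(Q^{a_1})+h(Q^{a_2})+Nh(Q)\preceq NH$. For these, $qh(Q^{u_i})\le h(Q^{a_i})+nh(Q)\preceq NH$.
\end{proof}

We attach a projection to $\Lambda$ as follows. Choose a maximal independent family of moderate integral linear forms on $\RR^n$ whose restrictions to $\Lambda$ have negligible norm. Their common kernel $V$ has a basis of moderate integer vectors $b_1,\dots,b_{n'}$, and we put
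\[ \pi_\Lambda=(x^{b_1},\dots,x^{b_{n'}}). \]
By Cramer's rule, the unit vectors of $\Lambda$ are at negligible distance from $V$. In particular $n'\ge2$.

\begin{thm}\label{thinthm}
Suppose that $Y$ contains the identity and is $H$-thin along $\Lambda$. Then $H\succ1$ and $\hmu(\pi_\Lambda(Y))\prec H$.
\end{thm}

\begin{proof}
Suppose first that $H$ is moderate. After a permutation of the coordinates, $\Lambda$ has a basis $u_1=(1,0,*)$, $u_2=(0,1,*)$ with entries bounded by $1$. Choose an integer $q\succ1$ with $qh(Q^{u_i})\le1$ on $\Sigma$. Choose integer vectors $a_1=(q,0,\alpha_1)$, $a_2=(0,q,\alpha_2)$ with $|a_i-qu_i|\le n$; then $h(Q^{a_i})\preceq1$ on $\Sigma$. The isogeny
\[ (w_1,w_2,w')\longmapsto\bigl(w_1(w')^{-\alpha_1},\ w_2(w')^{-\alpha_2},\ (w')^q\bigr) \]
has degree $q^{n-2}$ and pulls back $x^{a_1},x^{a_2},x_3,\dots,x_n$ to $w_1^q,\dots,w_n^q$. So a component $Y'$ of the preimage of $Y$ is transverse, with $\deg Y'\preceq q^{n-2}$ and $\mu(Y')\preceq1/q$. By \eqref{ad} we get $q^{1/(2n-3)}\preceq1$, a contradiction. Hence $H\succ1$.

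The curve $\pi_\Lambda(Y)$ is $H$-thin along the orthogonal projection of $\Lambda$ to $V$, written in the basis $b_i$. A moderate integral form in this basis has a moderate multiple which extends to a moderate integral form on $\RR^n$. By the maximality in the definition of $V$, we may therefore assume that
\begin{equation}\label{irr}
\text{no nonzero moderate integral form is negligible on }\Lambda,
\end{equation}
and we have to prove that $\hmu(Y)\prec H$. Let $0<\delta\le1$ with $1/\delta$ moderate. We shall show that $\hmu(Y)\le K\delta H$. Here and below $K,K_1$ are moderate numbers \emph{independent of $\delta$ and of the parameter $R$}, so this will suffice. ``For large $R$'' means for all moderate $R$ beyond a moderate bound which may depend on $\delta$. Put
\[ \Omega(\delta,R)=\{e\in\RR^n:\ |e|\le R,\ \dist(e,\Lambda)\le\delta\}, \]
and let $U(\delta,R)\subset\Qbar(Y)$ be spanned by the $x^e$ with $e\in\Omega(\delta,R)\cap\ZZ^n$.

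By Khinchin's flatness theorem (see \cite{KL}), if a convex body has no integer point, some nonzero integral form varies by at most $c$ on it. For a translate of $\Omega(\delta,R)$, such a form has norm at most $c/\delta$, and norm at most $c/R$ on $\Lambda$. So by \eqref{irr} there is a moderate $R_0(\delta)$ such that every translate of $\Omega(\delta,R_0(\delta))$ contains an integer point. As $\RR^n$ is connected, the integer points of the doubled body generate $\ZZ^n$. Applying this with $\delta/2$, we see that $\Omega(\delta,R)\cap\ZZ^n$ generates $\ZZ^n$ for large $R$.

\smallskip
\emph{Step 1: $R/K_1\le\dim U(\delta,R)\le KR$ for large $R$.}
The upper bound follows by counting poles. Let $\wp$ be a zero of $x_1$ on the smooth complete model of $Y$, and put $\nu(e)=\ord_\wp x^e$. By \eqref{irr} there is $u\in\Lambda$ with $\nu(u)=1$ and $|u|\le K$. Let $J$ be a moderate positive integer bounding $|\nu|$ on $\Omega_0=\Omega(\delta/2,R_0(\delta/2))$. For $0\le i\le R/(16KJ)$ choose an integer point $e_i\in4iJu+\Omega_0$, so that $|\nu(e_i)-4iJ|\le J$.

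The hyperplane $\ker\nu$ contains a line of $\Lambda$. By Dirichlet's theorem it contains a nonzero moderate integer vector $v$ with $\dist(v,\Lambda)\le\delta/(2J)$. The function $\tau=x^v-x^v(\wp)$ vanishes at $\wp$ to some finite order $\omega\ge1$. The differential $dx^v/x^v$ has only simple poles, at the zeros and poles of the coordinates, and the genus is moderate. Hence $\omega\le K$, whatever $v$ is.

The functions $x^{e_i}\tau^j$ with $0\le j\le J/\omega$ have distinct orders at $\wp$, and lie in $U(\delta,R)$ for large $R$. There are at least $R/(16K\omega)$ of them.

\smallskip
\emph{Step 2: for large $R$, each $x_l$ is a quotient of two elements of $U(\delta,R)$.}
Let $U=U(\delta',R')$, with $1/\delta'$ moderate and $R'$ large. It maps $Y$ birationally to a nondegenerate curve in $\PP_\rho$, where $\rho=\dim U-1$. The degree $\Delta\le KR'$ of this curve is that of the least common polar divisor of $U$. Castelnuovo's inequality \cite[Ch.~III, \S2]{ACGH} states that
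\[ \dim U^L-\dim U^{L-1}\ge\min\{\Delta,\ L(\rho-1)+1\}. \]
By Step 1, the minimum is $\Delta$ for $L\ge L_0$, where $L_0$ is moderate and independent of $\delta',R'$. For $L=4L_0$ we get $\dim U^L\ge3L_0\Delta$. On the other hand, counting poles,
\[ \dim(U^L+x_lU^L)\le4L_0\Delta+\deg Y+1<6L_0\Delta. \]
So $U^L\cap x_lU^L\ne0$. It remains to take $\delta'=\delta/L$.

\smallskip
\emph{Step 3: for large $R$, there are Laurent polynomials supported in $\Omega(2\delta,R)$ and vanishing on $Y$ whose differentials have rank $n-1$ at a general point of $Y$.}
Choose independent moderate integer vectors $e_1,\dots,e_n$ within distance $\delta$ of $\Lambda$. Then apply Step 2 with a much smaller $\delta'$. This gives a rational map $\varphi=(\varphi_1,\dots,\varphi_n)$ of $\GG^n$ to itself which is the identity on $Y$, with numerators and denominators supported in some $\Omega(\delta',R')$ and not vanishing identically on $Y$. Consider the functions
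\[ x^{e_i}-\varphi^{e_i}\quad(1\le i\le n),\qquad G_l(\varphi_1,\varphi_l)\quad(2\le l\le n), \]
which vanish on $Y$. If their differentials kill a vector $\xi$ at a general point of $Y$, the first group gives $d\varphi(\xi)=\xi$, and the second shows that $d\varphi(\xi)$ is tangent to $Y$. So the rank is $n-1$. Clearing denominators gives the required polynomials, provided that $\delta'(2\deg Y+\max|e_i|)\le\delta$.

\smallskip
\emph{Step 4: there are $n-1$ equations of $Y$, supported in $\Omega(3\delta,2R)$ and of height at most $K\delta H$, with generically independent differentials.}
Fix a large $R$, and let $I$ be the space of Laurent polynomials supported in $\mathcal A=\Omega(3\delta,2R)\cap\ZZ^n$ which vanish on $Y$. It has codimension at most $KR$ and is defined by evaluation on $\Sigma$. For $Q\in\Sigma$, and an orthonormal basis $u_1,u_2$ of $\Lambda$, the projective height of $(Q^e)_{e\in\mathcal A}$ is at most
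\begin{equation}\label{row}
cR\bigl(h(Q^{u_1})+h(Q^{u_2})\bigr)+c\,\delta h(Q)\le K\delta H.
\end{equation}
Since $|\mathcal A|$ is moderate and $H\succ1$, Lemma \ref{siegel} gives a basis of $I$ whose heights have sum at most $KR\delta H$. Fewer than $R/K_1$ of its elements have height above $KK_1\delta H$.

Suppose that the differentials of the other elements have rank less than $n-1$ over $\Qbar(Y)$. Then they kill a vector $\xi\in\Qbar(Y)^n$ not tangent to $Y$, and the $\Qbar$-linear map $I\to\Qbar(Y)$, $f\mapsto df(\xi)$, has rank less than $R/K_1$. But one of the polynomials $f_0$ of Step 3 has $df_0(\xi)\ne0$, and its multiples show that the image contains $U(\delta,R)\,df_0(\xi)$. This contradicts Step 1.

\smallskip
\emph{Step 5: the height of $Y$.}
Choose $Q\in\Sigma$ at which the Jacobian of the equations $f_i$ of Step 4 with respect to $x_2,\dots,x_n$ is invertible, and let $N=(\deg Y)^2$. By \eqref{row}, the Taylor coefficients of $f_i(Qx)$ at the identity, up to order $N$, have projective height at most $K\delta H$. (The binomial coefficients contribute a moderate term, which is less than $\delta H$.)

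The implicit function theorem expresses $x_2,\dots,x_n$ on $Q^{-1}Y$ as power series in $x_1-1$. Multiply the system by the inverse of its Jacobian at the identity. Then the coefficient of order $j\le N$ in these series is a polynomial of degree less than $2j$ in the Taylor coefficients of the system, with integer coefficients of total absolute value at most $c^j$. So it has height at most $K\delta H$.

By B\'ezout's theorem, the equation of the projection of $Q^{-1}Y$ to $(x_1,x_l)$ is determined by its degree and by its vanishing to order greater than $N$ on this branch. Cramer's rule and Lemma \ref{basic}(a) give $\hmu(Q^{-1}Y)\le K\delta H$. Finally $Q^{-1}$ lies on $Q^{-1}Y$, so Lemma \ref{basic}(d), with $u\in\Lambda$, gives $h(Q)\le K\delta H$. Hence $\hmu(Y)\le K\delta H$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}

The proof of Theorem \ref{general} has four parts:
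\begin{enumerate}
\item \textbf{A sequence of counterexamples:} we translate the failure of the theorem into the language of Section 2;
\item \textbf{Sorting the coordinates:} we split the coordinates into blocks with widely different heights, in such a way that no moderate monomial is smaller than expected;
\item \textbf{Removing the higher blocks:} two propositions, proved in the Appendix, turn many relations involving several blocks into the thinness of a single curve;
\item \textbf{The contradiction:} Theorem \ref{thinthm} then yields a monomial which is too small.
\end{enumerate}

\medskip
\noindent\textbf{4.1 A sequence of counterexamples:}
\smallskip

Suppose that Theorem \ref{general} fails for some $n$. For $\kappa=1,2,\dots$ choose a counterexample $X,\Gamma$, with a finite set $S$ of more than $(2d)^{\kappa(r+1)}$ points. The sequences $d$ and $r$ are fixed from now on. Call a number $N$ \emph{huge} if $N^{1/(r+1)}\succ1$, and a set huge if its cardinality is. A product of two numbers which are not huge is not huge. We have a transverse curve $X$ of moderate degree, a group $\Gamma$ of rank at most $r+c$, and a huge set $S\subset X$ with
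\begin{equation}\label{rel}
h_\Gamma(P^u)\prec|u|\qquad(P\in S,\ u\in\Lambda_P).
\end{equation}
This situation is preserved by three operations, which we use a bounded number of times: passing to a huge subset; applying an isogeny with moderate exponents; translating by a point and adjoining its coordinates to $\Gamma$.

We also need the following box principle. If each $P\in S$ is given a vector of moderate norm in a real normed space of dimension at most $c(r+1)$, then these vectors have negligible differences on a huge subset. Indeed $\varepsilon=|S|^{-1/(4c(r+1))}$ is negligible, and a ball of moderate radius is covered by at most $|S|^{1/2}$ balls of radius $\varepsilon$.

\medskip
\noindent\textbf{4.2 Sorting the coordinates:}
\smallskip

Say that a monomial $\chi$ is \emph{$H$-constant} on a set if $h(\chi(P)/\chi(P'))\prec H$ for all $P,P'$ in it. When the coordinates are split into blocks $(y_1,\dots,y_k,z)$, we write
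\[ x^{(j)}=(y_{j+1},\dots,y_k,z),\qquad Y=z(X),\qquad h_P=\lceil h(z(P))\rceil. \]
A \emph{dyadic interval} is an interval $[2^i,2^{i+1})$ with $i\in\ZZ$.

\begin{lem}\label{sort}
We may assume that the coordinates are split into nonempty blocks $(y_1,\dots,y_k,z)$, $k\ge0$, and that there are $H_1\succ\dots\succ H_k\succ1$ such that, for $1\le j\le k$:
\begin{itemize}
\item[(A)] $h(y_j(P))\preceq H_j$ and $h(x^{(j)}(P))\prec H_j$ on $S$;
\item[(B)] no moderate monomial in $x^{(j-1)}$ which involves $y_j$ is $H_j$-constant on a huge subset of $S$.
\end{itemize}
Moreover, either $z$ is a single coordinate, or one of the following holds:
\begin{itemize}
\item[(I)] there is $H\ge1$, with $H\prec H_k$ if $k\ge1$, such that $h(z(P))\preceq H$ on $S$, and either $H$ is moderate or no nontrivial moderate monomial in $z$ is $H$-constant on a huge subset;
\item[(II)] $h_P\ge\hmu(Y)$ on $S$, and on no huge subset does $h_P$ stay in one dyadic interval.
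\end{itemize}
\end{lem}

\begin{proof}
Start with $k=0$. Suppose that (A) and (B) hold and that $z$ has at least two coordinates. Translate $z$ so that it equals $1$ at a point of $S$ minimizing $\hmu(z(P)^{-1}Y)$. By Lemma \ref{basic}(b),
\begin{equation}\label{centre}
\hmu(Y)+h_P\preceq\hmu(z(P)^{-1}Y)\qquad(P\in S).
\end{equation}
If there is no huge subset on which $\hmu(Y)+h_P$ varies by a factor at most $2$, we discard the points with $h_P<\hmu(Y)$ and obtain (II).

Otherwise, pass to a huge subset on which this quantity lies in $[H/2,H]$. If $k\ge1$, then $H\prec H_k$ by (A) and Lemma \ref{basic}(c). Suppose that (I) fails, so that $H\succ1$. Choose as many independent moderate monomials in $z$ as possible which are $H$-constant on a common huge subset, and pass to that subset. There is at least one. There are fewer of them than coordinates in $z$: otherwise every coordinate of $z$ would be $H$-constant, and Lemma \ref{basic}(c) would give $\hmu(z(P)^{-1}Y)\prec H$, against \eqref{centre}.

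Complete these monomials to an isogeny by some coordinates of $z$, which form the block $y_{k+1}$. The chosen monomials, divided by their values at a point of $S$, form the new block $z$. With $H_{k+1}=H$, conditions (A) and (B) hold again. The process stops after fewer than $n$ steps.
\end{proof}

\medskip
\noindent\textbf{4.3 Removing the higher blocks:}
\smallskip

The next two propositions are ordinary statements about a single curve. The first deals with many points of comparable height.

\begin{prop}\label{mumford}
There is $c=c(n)$ with the following property. Let $X\subset\GG^n$ be transverse of degree at most $d$, with coordinates split into blocks $(y_1,\dots,y_k,z)$, $k\ge0$. Let $q\ge2d$, and let $s=(z^{a_1},z^{a_2})$ with independent integer vectors $a_i$, $|a_i|\le q$. Let $H_{k+1}=H\ge1$ and $H_j\ge q^cH_{j+1}$ for $j\le k$. Let $\beta_j$ be linear maps from $\RR^2$ to the exponent space of $y_j$, with $H_j|\beta_j(e)|\le q|e|H$. Suppose that all points of a set $S\subset X$, $|S|\ge q^c$, satisfy
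\[ h(y_j(P))\le H_j,\qquad h(z(P))\le H,\qquad h\Bigl(s(P)^e\prod_jy_j(P)^{\beta_j(e)}\Bigr)\le|e|H\quad(e\in\RR^2). \]
Then $\mu\bigl(s(P)^{-1}s(X)\bigr)\le c\,d^nH$ for some $P\in S$.
\end{prop}

It is essential that the last bound does not involve $q$. The second proposition deals with points of many different heights.

\begin{prop}\label{vojta}
There is $c=c(n)$ with the following property. Let $d\ge2$, and let $X$ be a curve of degree at most $d$ in a torus with coordinates $(y_1,\dots,y_p,z)$. Here $p\le d$, the $y_l$ are single coordinates, possibly constant on $X$, the block $z$ has between $2$ and $n$ coordinates, and $Y=z(X)$ is a transverse curve. Let $H_1,\dots,H_p$ be positive integers taking at most $n$ values. Suppose that each point $P$ of a set $S\subset X$ satisfies
\[ \hmu(Y)\le h_P,\qquad h_P\le H_l,\qquad h(y_l(P))\le H_l, \]
and has a plane $\Lambda'_P$, with linear forms $\beta_{P,l}$ on it, such that
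\[ H_l|\beta_{P,l}(u)|\le d|u|h_P,\qquad h\Bigl(z(P)^u\prod_ly_l(P)^{\beta_{P,l}(u)}\Bigr)\le d|u|\qquad(u\in\Lambda'_P). \]
If the $h_P$ meet at least $d^c$ dyadic intervals, then there are $P\in S$, an integer $q\ge d$ and a $q$-approximation $s$ to $\Lambda'_P$ with
\[ \hmu(Y)\le h_P/d,\qquad\mu\bigl(s(z(P)^{-1}Y)\bigr)\le qh_P/d. \]
\end{prop}

We return to the situation of Lemma \ref{sort}, and combine Proposition \ref{mumford} with Theorem \ref{thinthm}.

\begin{lem}\label{level}
Let $0\le j\le k$ and $x'=x^{(j)}$. Let $H'\ge1$ satisfy $h(x'(P))\preceq H'$ on $S$, and $H'\prec H_j$ if $j\ge1$. Suppose that each $P$ in a huge subset has a plane $\Lambda'_P$ in the exponent space of $x'$, and linear maps $\beta_{P,i}$ on it $(i\le j)$, with
\[ H_i|\beta_{P,i}(u)|\preceq|u|H',\qquad h_\Gamma\Bigl(x'(P)^u\prod_{i\le j}y_i(P)^{\beta_{P,i}(u)}\Bigr)\prec|u|H'\qquad(u\in\Lambda_P'). \]
Then $H'\succ1$ and, for one of these planes $\Lambda$, the components of $\pi_\Lambda(x')$ are $H'$-constant on a huge subset.
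\end{lem}

\begin{proof}
Choose an orthonormal basis $u_{P,1},u_{P,2}$ of $\Lambda'_P$, and elements $\gamma_{P,1},\gamma_{P,2}\in\Gamma_\RR$ at which the corresponding distances $h_\Gamma$ are attained. Their heights are $\preceq H'$. Apply the box principle to
\[ u_{P,l},\qquad(H_i/H')\,\beta_{P,i}(u_{P,l}),\qquad\gamma_{P,l}^{1/H'}\qquad(l=1,2,\ i\le j). \]
We obtain a huge set $S'$. Fix $P_0\in S'$, with its data $\Lambda,u_l,\beta_i$. Then
\begin{equation}\label{common}
h\Bigl(x'(P/P_0)^u\prod_{i\le j}y_i(P/P_0)^{\beta_i(u)}\Bigr)\le\varepsilon|u|H'\qquad(P\in S',\ u\in\Lambda)
\end{equation}
with $\varepsilon$ negligible.

Let $c$ be the constant of Proposition \ref{mumford}. Choose an integer $q_0\succ1$ with $q_0\varepsilon\le1$, such that $q_0^{2c}$ is at most $|S'|/2$ and at most each ratio of consecutive terms of $H_1,\dots,H_j,H'$. Let $s$ be a $q_0$-approximation to $\Lambda$ for the basis $u_1,u_2$. By (A) and \eqref{common}, Proposition \ref{mumford} applies to $P_0^{-1}X$, with $q=q_0^2$ and the maps $e\mapsto q_0\beta_i(e_1u_1+e_2u_2)$, once $H_1,\dots,H_j,H'$ are multiplied by a common moderate factor. It applies to every subset of $P_0^{-1}S'$ with at least $q^c$ elements. Writing $Y'=x'(X)$, we conclude that
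\[ \mu\bigl(s(x'(P)^{-1}Y')\bigr)\preceq H' \]
for at least half of the $P\in S'$.

For these $P$ we also have $\hmu(x'(P)^{-1}Y')\preceq H'$ by Lemma \ref{basic}(c). So Lemma \ref{test} shows that $x'(P)^{-1}Y'$ is $H'$-thin along $\Lambda$. Theorem \ref{thinthm} gives $H'\succ1$ and $\hmu\bigl(\pi_\Lambda(x'(P))^{-1}\pi_\Lambda(Y')\bigr)\prec H'$. Lemma \ref{basic}(b), applied to any two of these translates of $\pi_\Lambda(Y')$, completes the proof.
\end{proof}

\medskip
\noindent\textbf{4.4 The contradiction:}
\smallskip

Put $\eta_P=1+h_P$ if $z$ is a single coordinate, $\eta_P=H$ in case (I), and $\eta_P=h_P$ in case (II). For an exponent vector $u=(u_1,\dots,u_k,u_z)$, define
\[ \|u\|_P=\max\{H_1|u_1|,\dots,H_k|u_k|,\ \eta_P|u_z|\}. \]
Let $\sigma_P$ be the minimum of $\eta_P|u_z|$ over the $u\in\Lambda_P$ with $\|u\|_P=1$, attained at $u_P$. By considering the median of the $\sigma_P$ and halving $S$, we may assume that either $\sigma_P\prec1$ on $S$ or $\sigma_P\succeq1$ on $S$.

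\begin{itemize}
\item \emph{Suppose that $\sigma_P\prec1$.} Halving $S$ at most $k$ more times, we find $j$, $1\le j\le k$, such that $H_j|u_{P,j}|\succeq1$ and $H_i|u_{P,i}|\prec1$ for $i>j$. By \eqref{rel} and (A),
\[ h_\Gamma\Bigl(\prod_{i\le j}y_i(P)^{u_{P,i}}\Bigr)\prec1\preceq|u_{P,j}|H_j. \]
Let $v$ be the exponent vector of a coordinate of $z$; then $h(P^v)\prec H_j$. Let $\Lambda'_P$ be spanned by $u_{P,j}$ and $v$, and put $\beta_{P,i}(u_{P,j})=u_{P,i}$ and $\beta_{P,i}(v)=0$ for $i<j$. Lemma \ref{level} applies with $x'=x^{(j-1)}$ and $H'=H_j$. The plane $\Lambda$ contains a unit vector in the block $y_j$, so some component of $\pi_\Lambda$ involves $y_j$. This contradicts (B).

\smallskip
\item \emph{Suppose that $\sigma_P\succeq1$.} Then $z$ has at least two coordinates, and $\Lambda_P$ is the graph of linear maps $\beta_{P,i}$ over a plane $\Lambda'_P$ in the exponent space of $z$. For $u\in\Lambda'_P$ we have
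\begin{equation}\label{graph}
H_i|\beta_{P,i}(u)|\preceq|u|\eta_P,\qquad h_\Gamma\Bigl(z(P)^u\prod_iy_i(P)^{\beta_{P,i}(u)}\Bigr)\prec|u|.
\end{equation}
In case (I), Lemma \ref{level} with $x'=z$ and $H'=H$ contradicts both alternatives of (I).
\end{itemize}

There remains case (II), with \eqref{graph}. Put $H^*=\max_S h_P$. Approximating an Auerbach basis of $\Gamma_\RR$ in $\Gamma\otimes\QQ$ and rescaling, we find $\gamma_l\in\Qbar^\times$ which form a basis of $\Gamma_\RR$ and satisfy
\[ h(\gamma_l)\le H^*,\qquad H^*\max_l|b_l|\le2h\Bigl(\prod_l\gamma_l^{b_l}\Bigr)\quad(b_l\in\RR). \]
Adjoin the $\gamma_l$ to $X$ as constant coordinates. On an orthonormal basis of $\Lambda'_P$, the distance $h_\Gamma$ in \eqref{graph} is attained at elements of height $\preceq h_P$. We express them in the basis $\gamma_l$ and extend linearly. This gives \eqref{graph} with $h$ in place of $h_\Gamma$, the new coordinates having the bound $H^*$.

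By (II), the number $N$ of dyadic intervals met by the $h_P$ is huge. With the constant $c$ of Proposition \ref{vojta}, the integer $d^*=\lfloor N^{1/c}\rfloor$ is also huge. So it exceeds every moderate number, as well as the number of coordinates. Hence Proposition \ref{vojta} applies with $d^*$ for $d$, after the $H_i$ are multiplied by a moderate factor and rounded up.

Together with Lemma \ref{test}, it gives $P\in S$ such that $\hmu(Y)\prec h_P$ and $z(P)^{-1}Y$ is $h_P$-thin along $\Lambda=\Lambda'_P$. By Theorem \ref{thinthm}, both $\pi_\Lambda(Y)$ and its translate by $\pi_\Lambda(z(P))^{-1}$ have $\hmu\prec h_P$. Lemma \ref{basic}(b) gives $h(\pi_\Lambda(z(P)))\prec h_P$, and then Lemma \ref{basic}(d) gives $h(z(P))\prec h_P$. Since $h_P\succ1$, this is absurd. Theorem \ref{general} is proved. \qed

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be the lattice of the $a\in\ZZ^n$ for which $x^a$ is constant on $X$, let $r<n$ be its rank, and let $\Gamma\subset\CC^\times$ be the group of these constants. We may assume that $x_1,\dots,x_{n-r}$ are independent modulo constants. The projection $X_0$ to these coordinates is transverse of degree at most $d$, and the fibres of $X\to X_0$ have at most $d$ points.

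If $P^a=1$ with $P\in X$ and $a\ne0$, then $a\notin L\otimes\QQ$, because $X$ lies in no proper algebraic subgroup. So two independent relations remain independent modulo $L\otimes\QQ$. Hence, if $X_{(n-2)}$ is nonempty, then $n-r\ge2$, and two independent monomials take values in $\Gamma$ at the projection of each of its points.

Take finitely many of these projections. Together with $X_0$ and generators of $\Gamma$, they are defined over a finitely generated $\Qbar$-algebra. A general specialization to $\Qbar$ keeps $X_0$ irreducible of the same degree, keeps the points distinct, preserves the relations, and does not increase the rank of $\Gamma$. It also preserves the multiplicities in the divisors of the coordinates, and hence transversality. Theorem \ref{general} bounds the number of projections by $(2d)^{(r+1)\kappa'}$, where $\kappa'$ is its constant in dimension $n-r$. Multiplying by $d$ gives the result.
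\end{proof}

\section*{Appendix}

Here we prove Propositions \ref{mumford} and \ref{vojta}. For a Laurent polynomial $f=\sum f_\alpha x^\alpha$, put $\partial^\lambda f=\sum\binom\alpha\lambda f_\alpha x^\alpha$. Up to nonzero factors these are the usual derivatives, and $|\binom\alpha\lambda|\le2^{|\alpha|+|\lambda|}$.

We count vanishing conditions as follows. Let $Z=\prod Z_j$, where near a general point each irreducible variety $Z_j$ is a graph over some of its coordinates. To make all $\partial^\lambda f$ of order at most $T_j$ in the $j$th block vanish on $Z$, it suffices to do so for those which involve only the remaining coordinates. Also, polynomials of degree at most $L$ span a space of dimension at most $\deg Z_j\binom{L+\dim Z_j}{\dim Z_j}$ on $Z_j$ \cite{Cha}.

The \emph{index} of a polynomial at a point, with respect to degrees $d_j$, is the least value of $\sum|\lambda_j|/d_j$ over the derivatives not vanishing there, where $\lambda_j$ is the order in the $j$th block. We need two zero estimates.

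\begin{thm}[Dyson's lemma, \cite{EV}]\label{dyson}
Let $F\ne0$ be a polynomial in $k$ variables, of degrees at most $d_1\ge\dots\ge d_k$. Suppose that it has index at least $\varepsilon\in(0,1]$ at $N\ge2$ points, no two of which agree in any coordinate. Then
\[ N\varepsilon^k/k!\le\prod_j\Bigl(1+(N-2)\sum_{i>j}d_i/d_j\Bigr). \]
\end{thm}

\begin{thm}[{Faltings' product theorem, \cite[Theorems 1 and 2]{Eve}}]\label{product}
There is an absolute constant $c_0$ with the following property. Let $F\ne0$ be a form over $\Qbar$ of multidegree $(d_1,\dots,d_k)$ on a product of $k\ge2$ projective spaces, of total dimension $M$. Let $0<\varepsilon\le1$ and $A=(2M/\varepsilon)^{c_0M}$, and assume that $d_j\ge Ad_{j+1}$ for $j<k$. Let $Z_\sigma$ be the locus where $F$ has index at least $\sigma$. Then every common irreducible component of $Z_\sigma$ and $Z_{\sigma+\varepsilon}$, $\sigma>0$, is a product $\prod W_j$ with
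\[ \deg W_j\le A,\qquad d_j\,h(W_j)\le A\,(d_1+\dots+d_k+h(F)). \]
\end{thm}

Here $h(W_j)$ is Faltings' projective height. We use it only for points and curves in $\PP_2$, where it differs from the height of the point, or of the equation, by at most an absolute multiple of the degree.

\begin{proof}[Proof of Proposition \ref{mumford}]
Let $t$ be a coordinate of $z$, and let $n_j$ be the size of $y_j$. Let $C=s(X)$, with equation $G$, whose partial degrees have sum $g\le q^2$. Let $C_j$ be the image of $X$ under $(t,y_j)$. In the torus with coordinates $(s;t_1,y_1;\dots;t_k,y_k)$, consider
\[ Z=C\times C_1\times\dots\times C_k,\qquad w_P=\bigl(s(P);t(P),y_1(P);\dots;t(P),y_k(P)\bigr)\in Z. \]
Thus each higher block receives its own copy of the small coordinate $t$.

Let $D$ be sufficiently large in terms of all the data, and put $D_0=D/H$ and $D_j=D/H_j$. We look for a combination $f$ of the monomials $s^e\prod t_j^{i_j}y_j^{b_j}$ with integer exponents
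\[ e\in[0,D_0]^2,\qquad i_j\in[0,qD_j],\qquad b_j\in\beta_j(e)+[0,D_j]^{n_j}. \]
Their number is asymptotic to $D_0^2\prod qD_j^{n_j+1}$. The exponents in block $j\ge1$ are at most $3qD_j$ in absolute value. By the hypotheses, the vector of the values of these monomials at $w_P$ has projective height at most $cD$.

Let $T=\theta D_0/g$, with $0<\theta<1$. We require $\partial^\lambda f(w_P)=0$ for all $P\in S$ whenever
\[ |\lambda_0|\le2T,\qquad|\lambda_j|\le(n+2)D_j\quad(j\ge1). \]
These conditions follow from the vanishing of the same derivatives on $Z$. So their rank is at most
\[ c\,T\cdot gD_0\prod_j\bigl(D_j^{n_j}\cdot qdD_j\bigr). \]
For $\theta=1/(cd^n)$ this is at most half the number of unknowns. Lemma \ref{siegel} gives a solution $f\ne0$ with $h(f)\le cD$.

\begin{claim}
Let $F$ be a Laurent polynomial with exponents bounded by $D_0$ in $s$ and by $3qD_j$ in block $j\ge 1$. If $\partial^\lambda F(w_P)=0$ for all $P\in S$ whenever $|\lambda_0|\le T$ and $|\lambda_j|\le D_j$ $(j\ge1)$, then $F$ vanishes on $Z$.
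\end{claim}

Suppose not. Pull $F$ back to the $(k+1)$th power of the smooth complete model of $X$. It is a nonzero section of a product of line bundles of degrees at most $cq^2D_j$, $0\le j\le k$. Push its divisor forward to $(\PP_1)^{k+1}$, using $t$ on every factor. We obtain a nonzero polynomial of degrees at most $d_j=\lceil cq^{n+2}D_j\rceil$.

If $t$ is unramified at a place above $P\in S$, this polynomial is locally a multiple of the pull-back of $F$. So its index at $(t(P),\dots,t(P))$ is at least the smallest of $T/d_0,D_1/d_1,\dots,D_k/d_k$, which is at least $q^{-c_1}$ with $c_1=c_1(n)$. At most $cd^2$ places are ramified, and $t$ takes each value at most $d$ times.

Put $N=\lceil2^{k+2}(k+1)!\,q^{c_1(k+1)}\rceil$. If the constant in the proposition is large enough, we find $N$ such points with distinct values of $t$, and the $d_j$, arranged in decreasing order, have successive ratios at least $nN$. Theorem \ref{dyson} then gives $2^{k+2}\le2^{k+1}$. This proves the claim.

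Applying the claim to the derivatives of $f$, we see that
\begin{equation}\label{onZ}
\partial^\lambda f=0\text{ on }Z\qquad\text{whenever }|\lambda_0|\le T,\ \ |\lambda_j|\le(n+1)D_j\ \ (j\ge1).
\end{equation}
Next regard $f$ as a Laurent polynomial in $s$ and the $y_j$, and take a nonzero coefficient $F(t_1,\dots,t_k)$. It does not vanish on $Z$. By the claim, one of its derivatives, of order at most $D_j$ in $t_j$, is nonzero at some $w_P$. For fixed $e$, each exponent of $y_j$ ranges over an interval of length $D_j$. So we can differentiate further, at most $D_j$ times in each coordinate of $y_j$, and obtain a coefficient of $s^e$ which is nonzero at $w_P$.

Let $f_1(s)\ne0$ be the resulting derivative of $f$, with all the variables but $s$ specialized at $w_P$. By \eqref{onZ}, $G^{\lceil T\rceil}$ divides $f_1$. The polynomial $\xi\mapsto f_1(s(P)\xi)$ has height at most $cD$, so $T\,\mm(G(s(P)\xi))\le cD$. By \eqref{plane},
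\[ \mu(s(P)^{-1}C)\le\frac{cD}{Tg}=\frac{cH}\theta\le c\,d^nH.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{vojta}]
\emph{Parameters.} Put $\varrho=d(d+1)^2$, $m=2\varrho+2$ and $M=(p+2)m$. Let $c_1$ be a large integer depending on $n$, and $c_2$ a large integer depending on $n$ and $c_1$. Define $E_0=2$ and $E_{j+1}=E_j^{d^{c_2}}$. For some $j<n$, no ratio of consecutive distinct values of the $H_l$ lies in $(E_j,E_{j+1}]$. Put
\[ E=E_j,\qquad q=E^{d^{c_1}},\qquad E'=E_{j+1}=E^{d^{c_2}}. \]
After increasing each $H_l$ by a factor at most $E^n$, any two of them are equal or have ratio at least $E'$. We then have $H_l|\beta_{P,l}(u)|\le dE^n|u|h_P$.

Since $m\log E'$ is bounded by a fixed power of $d$, we can choose $P_1,\dots,P_m\in S$ such that, with $h_i=h_{P_i}$, each term of
\[ \hmu(Y),\ h_1,\ \dots,\ h_m,\ \min_lH_l \]
is at least $E'$ times the previous one. (The last term is omitted if $p=0$.) Let $s_i$ be a $q$-approximation to $\Lambda'_{P_i}$, for a basis $u_{i1},u_{i2}$. Let $C_i=s_i(Y)$, with equation $G_i$, whose partial degrees have sum $g_i\le cqd$. Put $\beta_{li}(e)=q\beta_{P_i,l}(e_1u_{i1}+e_2u_{i2})$.

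\smallskip
\emph{The higher coordinates lie on varieties of small dimension.} Fix $l$, let $t$ be a coordinate of $z$, and put $t_i=t(P_i)$ and $v_i(y)=(t_i^ay^b)_{0\le a,b\le d}$. Choose $I\subset\{1,\dots,m\}$ such that the $v_i(y_l(P_i))$, $i\in I$, form a basis of the span of all these $m$ vectors. The irreducible relation between $t$ and $y_l$ on $X$ is a linear form vanishing on this span. It does not vanish identically on any $v_i(y)$, because $t$ is not constant. So $\rho_l=|I|<(d+1)^2$.

Introduce variables $y_{l1},\dots,y_{lm}$. For each $i\notin I$, some maximal minor of the rows $v_{i'}(y_{li'})$, $i'\in I\cup\{i\}$, remains a nonzero polynomial in $y_{li}$ when the variables indexed by $I$ are given the values $y_l(P_{i'})$. These $m-\rho_l$ minors vanish at $(y_l(P_i))_i$. They have degree at most $d^c$ and height at most $d^ch_m$.

Let $F_l\subset\GG^m$ be a component of their zero set through that point. The point is isolated in its fibre over $\GG^I$, so $F_l$ has dimension $\rho_l$ and dominates $\GG^I$. We have $\deg F_l\le d^{cm}$. The points above sufficiently general torsion points of $\GG^I$ form a Zariski dense subset of $F_l$ of height at most $d^ch_m$.

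\smallskip
\emph{The auxiliary polynomial.} In the torus with the $M$ coordinates $s_i,y_{li}$, let
\[ Z=\prod_iC_i\times\prod_lF_l,\qquad w=\bigl((w_i)_i,(y_l(P_i))_{l,i}\bigr)\in Z,\qquad w_i=s_i(z(P_i)). \]
Let $D$ be sufficiently large and divisible, and put $D_i=D/h_i$, $D'_l=D/H_l$ and $T_i=q^{-1/2}D_i/g_i$. We look for a combination $f$ of the monomials $\prod s_i^{e_i}\prod y_{li}^{b_{li}}$ with
\[ e_i\in[0,D_i]^2,\qquad b_{li}\in\beta_{li}(e_i)+[0,D'_l]. \]
Their number is asymptotic to $\prod D_i^2\prod(D'_l)^m$. Since $h_i\ge qd$, the hypotheses show that their values at $w$ have projective height at most $cMD$. Take each $s_i$ as a block, and group the $y_{li}$ into blocks according to the value of $H_l$. After multiplication by a monomial, the degree in a block is at most $BD_i$, respectively $BD'_l$, for an integer $B=d^cE^nq$.

We require $\partial^\lambda f$ to vanish on $Z$ whenever its order in each $s_i$ is at most $T_i$ and its total order in $y_{l1},\dots,y_{lm}$ is at most $MD'_l$ for each $l$. As $\sum\rho_l\le\varrho$, the ratio of the number of conditions to the number of unknowns is asymptotically at most
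\[ \prod_i\frac{T_ig_i}{D_i}\cdot\prod_lM^m\,(\deg F_l)\,B^{\rho_l}\le q^{-m/2+\varrho}E^{d^c}=q^{-1}E^{d^c}. \]
This is less than $1/2$ if $c_1$ is large. We may impose the conditions at a Zariski dense set of points of $Z$ where $h(s_i)\le cq\hmu(Y)$ and $h(y_{li})\le d^ch_m$. Lemma \ref{siegel} then gives a solution $f\ne0$ with
\begin{equation}\label{tiny}
h(f)\le d^cBD/E'.
\end{equation}

\smallskip
\emph{The index.} We measure indices with respect to the numbers $D_i,D'_l$. Let $\iota$ be the index of $f$ at $w$, attained at $\lambda$. Differentiating at most $D'_l$ times in each $y_{li}$, we can make the coefficient of some $\prod s_i^{e_i}$ nonzero at $w$. Then at most $D_i$ derivatives in each coordinate of $s_i$ give a nonzero value. So $\iota\le M$, and the order of $\lambda$ in $y_{l1},\dots,y_{lm}$ is at most $MD'_l$. By construction of $f$, the order $|\lambda_{i_0}|$ in some $s_{i_0}$ must exceed $T_{i_0}$. Put $\varepsilon=q^{-2}$, so that $\varepsilon D_i\le T_i/2$ for all $i$ and $\iota\ge2\varepsilon$.

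We claim that the index is at least $\iota-\varepsilon$ at every point obtained from $w$ by moving each $w_i$ along $C_i$. Homogenize $f$ with the degrees $BD_i,BD'_l$, which divides indices by $B$. Choose an increasing chain of irreducible components through $w$ of the loci of index at least $\iota-j\varepsilon/M$, for $0\le j\le M$. They are proper subvarieties, so two consecutive ones coincide; call that one $W$. Theorem \ref{product} applies with
\[ A=(2M^2Bq^2)^{c_0M}, \]
since $A\le E'$ for large $c_2$. So $W$ is a product. By \eqref{tiny}, its factor $W_i\subset\PP_2$ in the block $s_i$ satisfies
\[ \deg W_i\le A,\qquad h(W_i)\le d^cAh_i/E'. \]
By \eqref{plane} we also have $h(G_i)\le q^c\hmu(Y)\le q^ch_i/E'$. If $W_i$ did not contain $C_i$, then $w_i$ would be an isolated point of $W_i\cap C_i$. Directly if $W_i$ is a point, and by resultants if it is a curve, we would get $h(w_i)\le(Aq)^ch_i/E'$. But Lemma \ref{basic}(d) gives $h(w_i)\ge d^{-c}h_i$. This is a contradiction for large $c_2$. So $W_i\supset C_i$ for all $i$, and the claim follows.

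\smallskip
\emph{Conclusion.} Write $i=i_0$. Apply to $f$ the part of $\partial^\lambda$ which does not involve $s_i$, and specialize all the other variables at $w$. We get a nonzero polynomial $f_1(s_i)$. By the claim, it vanishes along $C_i$ to order at least $|\lambda_i|-\varepsilon D_i\ge T_i/2$. The polynomial $\xi\mapsto f_1(w_i\xi)$ has height at most $cMD$. As at the end of the previous proof,
\[ \mu(w_i^{-1}C_i)\le\frac{cMD}{T_ig_i}=cMq^{1/2}h_i\le qh_i/d. \]
Since also $h_i\ge E'\hmu(Y)\ge d\hmu(Y)$, the point $P=P_i$ has the required properties.
\end{proof}

\end{document}
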